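\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{note}[theorem]{Note}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\pg}{\overline{\operatorname{pg}}}
\newcommand{\bsize}{\overline{\operatorname{size}}}
\newcommand{\eps}{\varepsilon}

\title{Counting Product Gates at Any Depth\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

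\begin{document}
\maketitle

\begin{abstract}
Kumar (ACM Trans.\ Comput.\ Theory 2020) showed that one product gate of unbounded fan-in approximates every complex form. Orzel (2025) showed that depth-three circuits in positive characteristic can need linearly many. We first prove a superpolynomial lower bound on the number of product gates in characteristic $p$, with no restriction on depth, fan-in, degree or approximation. An explicit form of degree $d$ needs $n^{\Omega(\sqrt{d/p})}$ of them once $d/p$ exceeds a constant, while one suffices for $d\le p$. The proof uses OpenAI's Euclidean pricing theorem. We then show that, for fixed $p$, the number of product gates determines border circuit size up to a quasi-polynomial, with an optimal exponent. Finally, we show that Kumar's theorem survives in characteristic $p$ up to Frobenius: for every form $f$ of degree $d$, one product approximates $f^q$, where $q$ is the $p$-part of $(d-1)!$. Thus taking a root can raise the number of product gates from one to superpolynomial.
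\end{abstract}

\newpage
\section{Introduction}
Given linear forms $L_1,\ldots,L_m$ over a field $\FF$, a single multiplication produces all of their elementary symmetric polynomials:
\begin{equation}\label{eq:product}
\prod_{j=1}^m(1+\eps L_j)=\sum_{i=0}^m\eps^i\,e_i(L_1,\ldots,L_m).
\end{equation}
Over $\mathbb C$, every form of degree $d$ occurs as the first nonconstant term of such a product, provided that $m$ may be as large as we like \cite{Shp02,Kum20}. This article asks how much such products can do in characteristic $p$.

We consider arithmetic circuits of any depth in which linear combinations are free and a product of arbitrarily many factors costs one. Let $\pg(f)$ be the least number of products needed to approximate $f$, in the sense of border complexity (see Section~\ref{sec:border}). If $f\in\overline{\Sigma^{[k]}\Pi\Sigma}$, then $\pg(f)\le k$. Kumar's theorem gives $\pg(f)\le1$ for every complex form. In positive characteristic, Orzel \cite{Orz25} found $n$-variate polynomials that lie in $\overline{\Sigma^{[k]}\Pi\Sigma}$ only for $k=\Omega(n)$. Our first result makes this bound superpolynomial and removes the restriction on depth.

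\begin{theorem}\label{thm:lower}
There are an absolute constant $c>0$ and explicit multilinear forms $f_{n,d}$ of degree $d$, with at most $nd$ variables and coefficients in $\{0,1\}$, with the following property. If $\chr(\FF)=p>0$, $d\ge p/c$, and $d\sqrt{\log d}\le c\log n$, then
\[
\pg(f_{n,d})\ge n^{c\sqrt{d/p}}.
\]
In particular, for fixed $p$, the Hamiltonian cycle polynomial satisfies $\pg(\mathrm{HC}_N)\ge N^{(\log N)^{1/2-o(1)}}$.
\end{theorem}

The second result applies to every polynomial. Let $\bsize(f)$ be the usual border circuit size, with gates of fan-in two, so that $\pg(f)\le\bsize(f)$. Put
\[
w_p(d)=1+(p-1)\lceil\log_p d\rceil .
\]

\begin{theorem}\label{thm:simulation}
Let $\chr(\FF)=p>0$. If $f$ has $n$ variables, degree $d\ge2$, and $\pg(f)=k$, then
\[
\bsize(f)\le k\,(n+k)^{w}\,d^{O(w)},\qquad w=w_p(d).
\]
If $\FF$ is algebraically closed, then for infinitely many $d$ there are $n$-variate forms of degree $d$ with $\pg(f)=1$ and $\bsize(f)=\Omega_d(n^{w})$.
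\end{theorem}

The third result recovers the theorems of Shpilka and Kumar in positive characteristic, at the price of a Frobenius power.

\begin{theorem}\label{thm:frobenius}
Let $\FF$ be algebraically closed of characteristic $p>0$, let $f$ be a form of degree $d\ge1$, and let $q$ be the largest power of $p$ dividing $(d-1)!$. There are linear forms $L_1,\ldots,L_m$ such that
\begin{equation}\label{eq:universal}
e_{qd}(L_1,\ldots,L_m)=f^q,\qquad e_i(L_1,\ldots,L_m)=0\quad(0<i<qd).
\end{equation}
Consequently, $f^q\in\overline{\Sigma^{[2]}\Pi\Sigma}$ and $\pg(f^q)\le1$.
\end{theorem}

When $d\le p$, we have $q=1$. Hence the hypothesis $d\ge p/c$ in Theorem~\ref{thm:lower} is necessary up to the value of the constant.

\subsection{Motivations}
\subparagraph*{Algebraic Complexity.}
Superpolynomial lower bounds for constant-depth circuits were proved in \cite{LST21} and carried to every field in \cite{For24}. In November 2026, Anthropic \cite{Cla26} and OpenAI \cite{OAI26a,OAI26b} proved superpolynomial lower bounds for general circuits, the strongest being $\exp(\Omega(\log^2N/(\log\log N)^2))$ for the Hamiltonian cycle polynomial. These bounds charge for the factors that enter a product. Over $\mathbb C$ they must do so, because of (\ref{eq:product}). Theorem~\ref{thm:lower} shows that, in each fixed positive characteristic, VNP stays hard when those factors are free.

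\subparagraph*{Border Complexity.}
Kumar's theorem is a standard example of the strength of approximation. The linear bound of \cite{Orz25} rules out that particular construction in characteristic $p$. It leaves room for a substitute that uses polynomially many products, or a few more layers. Theorems~\ref{thm:lower} and~\ref{thm:simulation} exclude any such substitute. For fixed $p$, a family of polynomial degree in polynomially many variables has quasi-polynomial $\pg$ if and only if it has quasi-polynomial border size.

\subparagraph*{Positive Characteristic.}
In characteristic zero, a circuit for a power of $f$ yields a circuit for $f$ \cite{Kal87}, and border complexity is closed under low-degree factors \cite{Bur04}. In characteristic $p$, the known arguments stop at a power $f^{p^j}$; see \cite{And20}. Theorems~\ref{thm:lower} and~\ref{thm:frobenius} show that the remaining step is false when one counts product gates: a Frobenius power of $\mathrm{HC}_N$ needs one product, while $\mathrm{HC}_N$ needs superpolynomially many at any depth.

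Factoring is also the link between lower bounds and polynomial identity testing \cite{KI04}. The consequences of the new lower bounds in characteristic zero are worked out in \cite{Goe26}. For our measure, the same method gives the following.

\begin{corollary}\label{cor:pit}
Fix a prime $p$. Over fields of characteristic $p$, the $s$-variate multilinear polynomials $C$ with $\pg(C)\le s$ have an explicit hitting set of size $2^{s^{o(1)}}$, with points in an extension field.
\end{corollary}

Over $\mathbb C$, such a set needs $\binom{s}{\lfloor s/2\rfloor}$ points already for one product, since it must hit every multilinear form of degree $\lfloor s/2\rfloor$. In characteristic $p$, some hypothesis on $C$ is necessary: by Theorem~\ref{thm:frobenius}, no finite set hits all forms with $\pg\le1$ in two or more variables.

\subsection{Proof techniques}
\subparagraph*{Proof of Theorem~\ref{thm:lower}.}
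The observation behind \cite{Orz25} is that $p$-th powers contribute nothing to the multilinear part of a polynomial. There it is combined with Newton's identities in degree $p+1$. We apply it to the logarithmic derivative of a product, which packages Newton's identities in all degrees. Such identities and derivatives have a long history in depth-three complexity \cite{SW01,DDS21}. In the quotient ring where we work, the geometric series for $1/(1+\ell)$ stops after $p$ terms. The logarithmic derivative of a gate therefore has degree at most $p$ in the earlier gates and their derivatives, whatever its fan-in.

This lets us descend through the circuit until we reach degrees between $d/(2p)$ and $d/2$. The output becomes a sum of tensors, each of low rank across some partition of its indices. To rule out such a sum we use the method of Euclidean prices, which is due to OpenAI \cite{OAI26a}. We follow its presentation by Raz \cite{Raz26}.

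\subparagraph*{Proof of Theorem~\ref{thm:simulation}.}
M\"obius inversion splits $1-z_1-\dots-z_m$ into one factor for each set of variables. We compute the logarithms of these factors over $\mathbb Q$. Up to degree $d$, a factor involving more than $w_p(d)$ variables turns out to be $1$ modulo $p$. Any product of affine forms with constant term one can then be regrouped into few factors, each depending on few variables.

\subparagraph*{Proof of Theorem~\ref{thm:frobenius}.}
A product over roots of unity isolates the monomial $y=z_1\cdots z_d$, with a coefficient divisible by $(d-1)!$. Modulo $p$ this term may disappear. We show that the first term to survive is exactly $y^q$. Both here and in the previous proof, reading congruences from a $p$-adic logarithm is a classical device, familiar from the Artin--Hasse exponential and Dwork's lemma \cite{Kob84}.

\begin{note}
We do not settle whether VP is closed under $p$-th roots, nor do we derandomize identity testing for all circuits in small characteristic. The product in Theorem~\ref{thm:frobenius} has very large fan-in, so it gives no small circuit in the usual sense. Theorem~\ref{thm:lower} and Corollary~\ref{cor:pit} depend on Theorem~\ref{thm:price}, which we quote from recent preprints. Theorems~\ref{thm:simulation} and~\ref{thm:frobenius} do not.
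\end{note}

\subsection{Summary}
Section~\ref{sec:prelim} fixes the model and states the results that we quote. Sections~\ref{sec:lower}, \ref{sec:simulation}, and~\ref{sec:frobenius} prove the three theorems in order. Appendix~\ref{app:price} contains the calculation with Euclidean prices, and Appendix~\ref{app:pit} proves Corollary~\ref{cor:pit}.

\section{Preliminaries}\label{sec:prelim}
We write $[n]=\{1,\ldots,n\}$. Logarithms of real numbers have base two unless indicated, and logarithms of power series are formal. The notation $g\equiv_d h$ means that $g$ and $h$ agree in all degrees at most $d$. A polynomial is \emph{constant-free} if its constant term is zero.

\subsection{Algebraic Circuits}
A \emph{circuit with $k$ products} over a field $\KK$ is a list $g_1,\ldots,g_k\in\KK[x_1,\ldots,x_n]$ in which $g_i$ is a product of finitely many affine combinations of $x_1,\ldots,x_n,g_1,\ldots,g_{i-1}$. It \emph{computes} every affine combination of the variables and the $g_i$.

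A \emph{unit circuit with $k$ products} is a list $z_1,\ldots,z_{n+k}$ with $z_i=x_i$ for $i\le n$ and
\begin{equation}\label{eq:unit}
1+z_i=\prod_j\bigl(1+\ell_{ij}(z_1,\ldots,z_{i-1})\bigr)\qquad(i>n),
\end{equation}
where the $\ell_{ij}$ are linear forms. It computes every affine combination of the $z_i$. All the $z_i$ are constant-free.

\begin{lemma}\label{lem:unit}
If $g$ is computed with $k$ products, then a unit circuit with at most $k(d+1)$ products computes some $g'\equiv_d g$.
\end{lemma}
\begin{proof}
Convert the gates in order. Up to $\equiv_d$, each factor of the current gate is $a+\ell$, where $a\in\KK$ and $\ell$ is a linear form in the $z_i$ built so far. The factors with $a\ne0$ multiply to a scalar times one product of the form (\ref{eq:unit}). If more than $d$ factors have $a=0$, then the gate is $\equiv_d0$. Otherwise, multiply them in one at a time, using
\[
(a+u)\ell=a\ell+(1+u)(1+\ell)-1-u-\ell .
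\]
Each of these steps takes one more product of the form (\ref{eq:unit}).
\end{proof}

\subsection{Border Complexity}\label{sec:border}
\begin{definition}
A circuit over $\FF(\eps)$ \emph{approximates} $f\in\FF[x]$ if it computes $f+\eps Q$ for some $Q\in\FF[\eps][x]$. We let $\pg(f)$ be the least number of products in such a circuit. We let $\bsize(f)$ be the least number of nodes in an ordinary circuit over $\FF(\eps)$, with gates of fan-in two, that approximates $f$.
\end{definition}

Enlarging the field cannot increase $\pg$, and neither can an affine substitution of the variables. We pass from approximations to Zariski closures through the following standard fact.

\begin{lemma}\label{lem:closure}
Let $\FF$ be algebraically closed and let $\phi:\FF^a\to\FF^b$ be a polynomial map. If $u\in\FF[\eps]^b$ belongs to $\phi(\FF(\eps)^a)$, then $u(0)$ lies in the Zariski closure of $\phi(\FF^a)$.
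\end{lemma}
\begin{proof}
If $P$ vanishes on $\phi(\FF^a)$, then $P\circ\phi$ is the zero polynomial. Thus $P(u)=0$, and we may set $\eps=0$.
\end{proof}

\subsection{Valuations}
Let $v$ be the $p$-adic valuation on $\mathbb Q$, and let $s_p(a)$ be the sum of the base-$p$ digits of $a$. Legendre's formula says that $(p-1)\,v(a!)=a-s_p(a)$. We have
\begin{equation}\label{eq:log}
\log(1-z_1-\dots-z_m)=-\sum_{\alpha\in\NN^m\setminus\{0\}}\lambda(\alpha)z^\alpha,
\qquad \lambda(\alpha)=\frac{(|\alpha|-1)!}{\alpha_1!\cdots\alpha_m!},
\end{equation}
and Legendre's formula gives
\begin{equation}\label{eq:valuation}
(p-1)\,v(\lambda(\alpha))=\sum_is_p(\alpha_i)-1-s_p(|\alpha|-1).
\end{equation}

\begin{lemma}\label{lem:exp}
Let $h\in\mathbb Q[[z_1,\ldots,z_m]]$ have constant term zero. If every coefficient of $h$ in degree at most $d$ has valuation at least one, then the same holds for $\exp(h)-1$.
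\end{lemma}
\begin{proof}
For $j\ge1$, the coefficients of $h^j/j!$ in these degrees have valuation at least $j-v(j!)\ge1$.
\end{proof}

\subsection{Euclidean Prices}
A \emph{placed tensor} is a tensor with a point of $\mathbb R^D$, called a \emph{site}, assigned to each index. Several indices may share a site. A \emph{wire of dimension $b$} is the $b\times b$ identity matrix, with its two indices placed. For a finite nonempty set $S\subseteq\mathbb R^D$, put
\[
\delta(S)=\sqrt{2\pi}\;\mathbb E\max_{y\in S}\langle\xi,y\rangle,
\]
where $\xi$ is a standard Gaussian vector. If $S$ consists of unit vectors, the usual bound on a Gaussian maximum gives $\delta(S)\le\sqrt{4\pi\ln|S|}$.

\begin{theorem}[OpenAI \cite{OAI26a}; see Theorems 1 and 2 of \cite{Raz26}]\label{thm:price}
For every field and every $D\ge1$, there is a function $H$ on placed tensors, finite on nonzero tensors and equal to $-\infty$ on zero tensors, with the following properties.
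\begin{enumerate}
\item $H(T\otimes U)=H(T)+H(U)$.
\item Applying a linear map to the joint factor at each site does not increase $H$. One-dimensional factors may be inserted or omitted.
\item A wire of dimension $b$ between $y$ and $y'$ has $H=\|y-y'\|\log b$.
\item If $T_1,\ldots,T_m$ have the same format and placement, with set of sites $S$, then
\[
H(T_1+\dots+T_m)\le\max_iH(T_i)+\delta(S)\log m.
\]
\item For a fixed format and placement, each set $\{T:H(T)\le h\}$ is Zariski closed.
\end{enumerate}
\end{theorem}

\section{A Lower Bound at Every Depth}\label{sec:lower}
In this section we prove Theorem~\ref{thm:lower}. Split the variables into blocks $X_1,\ldots,X_d$. Let $\mathcal A$ be the quotient of $\KK[x]$ by all products of two variables from the same block, including squares. Then
\[
\mathcal A=\bigoplus_{I\subseteq[d]}\mathcal A_I,
\]
where $\mathcal A_I$ is spanned by the monomials with exactly one variable from each block in $I$ and no others. Write $g_I$ for the component of $g$ in $\mathcal A_I$. Polynomials related by $\equiv_d$ have the same image in $\mathcal A$.

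\begin{definition}
An element $T\in\mathcal A_{[d]}$ is \emph{$(t,R)$-split} if
\[
T=\sum_{\substack{J\subseteq[d]\\ t<|J|\le d/2}}\ \sum_{r=1}^R a_{J,r}\,b_{J,r},
\qquad a_{J,r}\in\mathcal A_J,\quad b_{J,r}\in\mathcal A_{[d]\setminus J}.
\]
\end{definition}

Before treating a whole circuit, we look at one gate in characteristic two.

\begin{example}
Let $\chr(\KK)=2$ and $g=\prod_j(1+L_j)$, with the $L_j$ linear. Write $L_j=\sum_uL_{j,u}$ according to the blocks, and put $\kappa_{uu'}=\sum_jL_{j,u}L_{j,u'}$. In $\mathcal A$ we have $(1+L_j)^{-1}=1+L_j$. Differentiating $g$ along a block $u\in I$, with $|I|\ge2$, gives
\[
g_I=g_{\{u\}}\,g_{I\setminus\{u\}}+\sum_{u'\in I\setminus\{u\}}\kappa_{uu'}\,g_{I\setminus\{u,u'\}}.
\]
So $d$ linear forms and $\binom d2$ bilinear forms determine the image of $g$ in $\mathcal A$, however many factors $g$ has.
\end{example}

The same recursion works for any $p$, and it works when the factors involve earlier gates.

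\begin{lemma}\label{lem:split}
Let $\chr(\KK)=p>0$, let $d\ge2p$, and put $t=\lfloor d/(2p)\rfloor$. If $g$ is computed with $k$ products over $\KK$, then $g_{[d]}$ is $(t,k(d+1)^2)$-split.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:unit}, we may use a unit circuit with $k'\le k(d+1)$ products. We work in $\mathcal A$ throughout. Every constant-free $\ell\in\mathcal A$ satisfies $\ell^p=0$, because the $p$-th power map is additive and kills every nonconstant monomial. Hence $(1+\ell)^{-1}=\sum_{a=0}^{p-1}(-\ell)^a$.

For $u\in[d]$, the derivation $\theta_u=\sum_{x\in X_u}x\,\partial/\partial x$ passes to $\mathcal A$. It acts on $\mathcal A_I$ as the identity if $u\in I$, and as zero otherwise. For each product gate $i$, define
\begin{equation}\label{eq:omega}
\omega_{i,u}=\sum_j\theta_u(\ell_{ij})\sum_{a=0}^{p-1}(-\ell_{ij})^a .
\end{equation}
The product rule applied to (\ref{eq:unit}) gives $\theta_uz_i=\omega_{i,u}(1+z_i)$. Since $\omega_{i,u}$ is constant-free, for $u\in I$ we obtain
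\begin{equation}\label{eq:recursion}
(z_i)_I=\sum_{\emptyset\ne B\subseteq I}(\omega_{i,u})_B\,(1+z_i)_{I\setminus B}.
\end{equation}

Let $\mathcal I$ be the ideal generated by the components $(z_i)_J$ and $(\omega_{i,u})_J$, where $i$ ranges over the product gates, $u\in[d]$, and $t<|J|\le pt$. For each $J$ there are at most $k'(d+1)$ generators.

\begin{claim}
If $|I|>t$, then every $(z_i)_I$ and every $(\omega_{i,u})_I$ belongs to $\mathcal I$.
\end{claim}

We prove the claim by induction on $i$, and for fixed $i$ by induction on $|I|$. If $z_i$ is a variable, then $(z_i)_I=0$, since $t\ge1$. For a product gate, the case $|I|\le pt$ holds by definition, so suppose that $|I|>pt$.

By (\ref{eq:omega}), $(\omega_{i,u})_I$ is a linear combination of products $(z_{h_1})_{B_1}\cdots(z_{h_a})_{B_a}$, where $a\le p$, all $h_r<i$, and the $B_r$ partition $I$. Some $B_r$ has more than $t$ elements, so each such product lies in $\mathcal I$. This settles $\omega_{i,u}$ for all $I$.

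Now consider (\ref{eq:recursion}) for any $u\in I$. Since $|I|>2t$, each term has $|B|>t$ or $|I\setminus B|>t$. In the first case $(\omega_{i,u})_B\in\mathcal I$. In the second case $(1+z_i)_{I\setminus B}=(z_i)_{I\setminus B}$ lies in $\mathcal I$, by the induction on $|I|$. The claim follows.

The element $g_{[d]}$ is a linear combination of the $(z_i)_{[d]}$, so it lies in $\mathcal I$. Express it through the generators and take the component in $\mathcal A_{[d]}$. As $pt\le d/2$, this is the required splitting.
\end{proof}

We now define the hard forms. Fix an explicit family of expanders $G_d=([d],E)$, with maximum degree at most $\Delta$, in which every set $J$ of at most $d/2$ vertices has at least $\gamma|J|$ edges leaving it. Here $\Delta$ and $\gamma>0$ are absolute constants; see \cite{HLW06,Alo21}. Let $E_u$ be the set of edges at $u$, put $b=\lfloor n^{1/\Delta}\rfloor$, and define
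\[
f_{n,d}=\sum_{\sigma:E\to[b]}\ \prod_{u\in[d]}x_{u,\sigma|_{E_u}} .
\]
The block $X_u$ consists of the variables with first index $u$. It has $b^{|E_u|}\le n$ elements.

\begin{proposition}\label{prop:graph}
There is an absolute constant $c_0>0$ with the following property. Let $\FF$ be algebraically closed, let $d\ge2$, and suppose that $d\sqrt{\log d}\le c_0\log b$. If $f_{n,d}$ is in the Zariski closure of the $(t,R)$-split elements, then
\[
R>b^{\frac12\sqrt{\gamma(t+1)}}.
\]
\end{proposition}

This is an instance of OpenAI's method. We prove it in Appendix~\ref{app:price}, since we need these particular parameters.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $\FF$ is algebraically closed. We prove the bound for every polynomial $g$ with $g_{[d]}=f_{n,d}$; this extra generality is used in Appendix~\ref{app:pit}.

Suppose that $g+\eps Q$ is computed with $k$ products over $\FF(\eps)$. By Lemma~\ref{lem:split}, the element $f_{n,d}+\eps Q_{[d]}$ is $(t,R)$-split over $\FF(\eps)$, where $t+1>d/(2p)$ and $R=k(d+1)^2$. The split elements form the image of a polynomial map, so Lemma~\ref{lem:closure} places $f_{n,d}$ in their closure over $\FF$.

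If $c$ is small enough, the hypotheses imply that $b\ge n^{1/(2\Delta)}$, that $(d+1)^2\le n$, and that Proposition~\ref{prop:graph} applies. Therefore
\[
k\ge n^{c_1\sqrt{d/p}-1},\qquad c_1=\frac{\sqrt{\gamma/2}}{4\Delta}.
\]
Since $d/p\ge1/c$, this is at least $n^{c\sqrt{d/p}}$ for small $c$.

For the last statement, fix $p$ and take $d=\lfloor c\log n/\sqrt{\log\log n}\rfloor$. The bound becomes $n^{(\log n)^{1/2-o(1)}}$. This family is in VNP by Valiant's criterion. The Hamiltonian cycle polynomial is VNP-complete under projections over every field \cite{Val79,Bur00}. Thus $f_{n,d}$ is a projection of $\mathrm{HC}_N$ for some $n=N^{\Omega(1)}$, and projections do not increase $\pg$.
\end{proof}

\section{Removing Large Products}\label{sec:simulation}
In this section we prove Theorem~\ref{thm:simulation}. We must now keep all monomials of degree at most $d$, so the geometric series no longer stops after $p$ terms. What remains true is that a product is determined by its restrictions to small sets of variables.

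\begin{lemma}\label{lem:local}
Let $\chr(\KK)=p>0$, and let $\ell_1,\ldots,\ell_M$ be linear forms over $\KK$ in indeterminates $z_1,\ldots,z_m$. There are polynomials $P_S\in\KK[z_i:i\in S]$ of degree at most $d$ such that
\[
\prod_{j=1}^M(1+\ell_j)\equiv_d\prod_{\substack{S\subseteq[m]\\ |S|\le w_p(d)}}P_S .
\]
\end{lemma}
\begin{proof}
Put $w=w_p(d)$. For $S\subseteq[m]$, consider the power series with integer coefficients
\[
U_S=\prod_{T\subseteq S}\Bigl(1-\sum_{i\in T}z_i\Bigr)^{(-1)^{|S\setminus T|}} .
\]
By (\ref{eq:log}) and inclusion--exclusion,
\[
\log U_S=-\sum_{\operatorname{supp}\alpha=S}\lambda(\alpha)z^\alpha\quad(S\ne\emptyset),
\qquad\text{and so}\qquad
\prod_{S\subseteq[m]}U_S=1-z_1-\dots-z_m .
\]
Suppose that $|S|>w$, that $\alpha$ has support $S$, and that $|\alpha|\le d$. The integer $|\alpha|-1$ has at most $\lceil\log_pd\rceil$ digits, so $s_p(|\alpha|-1)\le w-1$. By (\ref{eq:valuation}),
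\[
(p-1)\,v(\lambda(\alpha))\ge|S|-w>0 .
\]
Valuations are integers, so $v(\lambda(\alpha))\ge1$. Lemma~\ref{lem:exp} shows that $U_S\equiv_d1$ modulo $p$. Over $\KK$ we therefore have
\[
1-z_1-\dots-z_m\equiv_d\prod_{|S|\le w}U_S .
\]
Write $\ell_j=\sum_ia_{ji}z_i$, and let $P_S$ be the truncation to degree $d$ of $\prod_jU_S(-a_{j1}z_1,\ldots,-a_{jm}z_m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simulation}]
Take a circuit with $k$ products computing $f+\eps Q$. By Lemma~\ref{lem:unit}, pass to a unit circuit with $k'\le k(d+1)$ products, and put $m=n+k'$. Replace each product by the expression in Lemma~\ref{lem:local}, with $\KK=\FF(\eps)$. The inputs to a gate are constant-free, so these replacements change no term of degree at most $d$ in $x$.

Each gate now has at most $(m+1)^w$ factors. Each factor has at most $(d+1)^w$ monomials, and each monomial takes $O(d)$ operations. This gives an ordinary circuit of size
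\[
O\bigl(k'd\,(m+1)^w(d+1)^w\bigr)\le k(n+k)^wd^{O(w)}.
\]
Computing homogeneous components gate by gate, and keeping those of degree at most $d$, costs a further factor $O(d^2)$. The resulting circuit approximates $f$.

For the second statement we use Theorem~\ref{thm:frobenius}, whose proof is independent of this section. Let $e=p^j$ with $j\ge1$. Legendre's formula gives $v((e-1)!)=(e-1)/(p-1)-j$. Put $q=p^{v((e-1)!)}$ and $d=qe$. Then
\[
d=p^{(e-1)/(p-1)},\qquad w_p(d)=e .
\]
The $q$-th powers of forms of degree $e$ make up a linear space of dimension $\binom{n+e-1}{e}=\Omega_d(n^e)$. Every nonzero member has degree $d$ and $\pg=1$.

There are finitely many ordinary circuits with $s$ nodes, apart from the choice of at most $s$ constants. By Lemma~\ref{lem:closure}, the forms of degree $d$ with $\bsize\le s$ therefore lie in a variety of dimension at most $s$. Hence some member of our space has $\bsize\ge\binom{n+e-1}{e}$.
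\end{proof}

\section{The Symmetric Model up to Frobenius}\label{sec:frobenius}
In this section we prove Theorem~\ref{thm:frobenius}. Put $r=v((d-1)!)$, so that $q=p^r$, and put $D=qd$. Choose an integer $m>D$ that is prime to $p$. Let $\Gamma$ be the group of $d$-tuples of complex $m$-th roots of unity whose product is one, and define
\[
P(z_1,\ldots,z_d)=\prod_{a\in\Gamma}(1-a_1z_1-\dots-a_dz_d),\qquad y=z_1\cdots z_d .
\]
The sum $\sum_{a\in\Gamma}a^\alpha$ equals $m^{d-1}$ if all entries of $\alpha$ are congruent modulo $m$, and is zero otherwise. When $|\alpha|\le D<m$, congruent entries are equal. So (\ref{eq:log}) gives
\begin{equation}\label{eq:period}
\log P\equiv_D-m^{d-1}\sum_{t=1}^q\lambda_ty^t,\qquad\lambda_t=\frac{(td-1)!}{(t!)^d}.
\end{equation}
The coefficients of $P$ in degree at most $D$ are thus rational. They are also algebraic integers, so they lie in $\ZZ$. The smallest case with $q>1$ shows what happens modulo $p$.

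\begin{example}
Let $p=2$ and $d=3$, so that $q=2$. Here $\lambda_1=2$ and $\lambda_2=15$. With the odd number $M=m^2$,
\[
P\equiv_6 1-2My+(2M^2-15M)y^2 ,
\]
which is $1+y^2$ modulo two. The cubic term disappears, as it must by \cite{Orz25}, and its square takes its place.
\end{example}

\begin{lemma}\label{lem:monomial}
Modulo $p$, we have $P\equiv_D1+\beta y^q$ for some nonzero $\beta\in\FF_p$.
\end{lemma}
\begin{proof}
The integer $(td)!/(t!)^d$ counts ordered partitions of $[td]$ into $d$ blocks of size $t$, so it is divisible by $d!$. Hence
\[
v(\lambda_t)=v\Bigl(\frac{(td)!}{(t!)^d}\Bigr)-v(d)-v(t)\ge r-v(t).
\]
For $t<q$, this is at least one. For $t=q$, Legendre's formula and $s_p(qd)=s_p(d)$ give
\[
v\Bigl(\frac{(qd)!}{(q!)^d}\Bigr)=\frac{qd-s_p(d)-d(q-1)}{p-1}=v(d!),
\]
so $v(\lambda_q)=0$. By (\ref{eq:period}),
\[
P\equiv_D\exp\Bigl(-m^{d-1}\sum_{t<q}\lambda_ty^t\Bigr)\cdot\bigl(1-m^{d-1}\lambda_qy^q\bigr).
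\]
By Lemma~\ref{lem:exp}, the first factor is $1$ modulo $p$ in these degrees. Take $\beta$ to be the residue of $-m^{d-1}\lambda_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frobenius}]
Let $\zeta$ be a primitive complex $m$-th root of unity. Since $\FF$ is algebraically closed, there is a ring homomorphism $\ZZ[\zeta]\to\FF$. Under it, $P$ becomes a product of affine forms with constant term one, and $P\equiv_D1+\beta y^q$.

For each term $\mu=a\,x_{i_1}\cdots x_{i_d}$ of $f$, substitute $z_1=\beta^{-1}a\,x_{i_1}$ and $z_h=x_{i_h}$ for $h>1$. As $\beta^q=\beta$, the result is $\equiv_D1+\mu^q$. Multiplying over all terms of $f$ gives linear forms $L_j$ with
\[
\prod_j(1+L_j)\equiv_D1+\sum_\mu\mu^q=1+f^q .
\]
Comparing homogeneous components proves (\ref{eq:universal}). By (\ref{eq:product}), the circuit $\eps^{-D}\bigl(\prod_j(1+\eps L_j)-1\bigr)$ approximates $f^q$.
\end{proof}

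\begin{remark}
No smaller exponent works in (\ref{eq:universal}) for all $f$. Suppose that $\prod_j(1+L_j)\equiv_{td}1+y^t$ with $1\le t<q$. Substitute $z_i\mapsto a_iz_i$ and multiply over the image of $\Gamma$ in $\FF^d$. Each factor $1+L_j$ turns into a copy of $P$ with rescaled variables, which is $\equiv_{td}1$ by Lemma~\ref{lem:monomial}. The right side turns into $1+m^{d-1}y^t$, and $m^{d-1}\ne0$ in $\FF$. This is a contradiction.
\end{remark}

\newpage
\appendix

\section{The Price of the Expander Form}\label{app:price}
This appendix proves Proposition~\ref{prop:graph}. The idea of comparing wires with a network that has two auxiliary sites is OpenAI's; see Section 5 of \cite{Raz26}.

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Regard an element of $\mathcal A_{[d]}$ as a tensor with one index of dimension $b$ for each half-edge of $G_d$. Then $f_{n,d}$ is the tensor product of one wire for each edge. Work in $\mathbb R^E$, and place the two halves of an edge at the corresponding coordinate vector and at its negative. Write $y_h$ for the site of the half-edge $h$. By properties 1 and 3 of Theorem~\ref{thm:price},
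\[
H(f_{n,d})=2|E|\log b .
\]

Suppose that $1\le R\le b^{\frac12\sqrt{\gamma(t+1)}}$. Fix $J$ with $t<|J|\le d/2$, and consider $T_J=\sum_{r\le R}a_{J,r}b_{J,r}$. Let $\mathcal H$ be the set of half-edges at vertices of $J$, so that $|\mathcal H|\le\Delta|J|$. Put
\[
W=\sum_{h\in\mathcal H}y_h,\qquad u=\frac{W}{2\Delta|J|}.
\]
An edge inside $J$ contributes zero to $W$, and the edges leaving $J$ contribute orthonormal vectors. Hence $\|W\|^2\ge\gamma|J|$, and in particular $\log R\le\frac12\|W\|\log b$. Also $0<\|u\|\le1/2$, so $u$ and $0$ are distinct new sites.

Form a network with a wire of dimension $b$ from $u$ to $y_h$ for each $h\in\mathcal H$, a wire of dimension $b$ from $0$ to every other $y_h$, and a wire of dimension $R$ from $u$ to $0$. At $u$, apply the linear functional whose values are the coefficients of the $a_{J,r}$. At $0$, do the same with the $b_{J,r}$. The result is $T_J$. By properties 1--3,
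\[
H(T_J)\le\Bigl(\sum_{h\in\mathcal H}\|y_h-u\|+2|E|-|\mathcal H|\Bigr)\log b+\|u\|\log R .
\]
The inequality $\sqrt a\le(1+a)/2$ gives $\|y_h-u\|\le1-\langle y_h,u\rangle+\|u\|^2/2$. Therefore
\begin{align*}
\frac{H(T_J)}{\log b}
&\le2|E|-\langle W,u\rangle+\frac{\Delta|J|}{2}\|u\|^2+\frac12\|u\|\,\|W\|\\
&=2|E|-\frac{\|W\|^2}{\Delta|J|}\Bigl(\frac12-\frac18-\frac14\Bigr)
\le2|E|-\frac{\gamma}{8\Delta}.
\end{align*}

A split element is a sum of at most $2^d$ such tensors, placed at no more than $\Delta d$ unit vectors. By property 4, its price is at most
\[
2|E|\log b-\frac{\gamma}{8\Delta}\log b+d\sqrt{4\pi\ln(\Delta d)} .
\]
By property 5, the same bound holds on the Zariski closure. If $c_0$ is small enough, it is strictly less than $2|E|\log b$. So $f_{n,d}$ is not in that closure.
\end{proof}

\section{Hitting Sets}\label{app:pit}
This appendix proves Corollary~\ref{cor:pit}, using the generator of Kabanets and Impagliazzo \cite{KI04}. In place of their factoring step we use a single product gate.

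\begin{proof}[Proof of Corollary~\ref{cor:pit}]
Work over the algebraic closure, and let $s$ be large. Put $n=2^{\lceil(\log s)^{0.7}\rceil}$ and $d=\lfloor c\log n/\sqrt{\log\log n}\rfloor$. Let $f=f_{n,d}$, and let $N\le nd$ be its number of variables. By the proof of Theorem~\ref{thm:lower}, every $g$ with $g_{[d]}=f$ satisfies
\begin{equation}\label{eq:hard}
\pg(g)\ge2^{(\log s)^{1.05-o(1)}} .
\end{equation}

Take an explicit design $S_1,\ldots,S_s\subseteq[\ell]$ with $\ell=O(N^2)$, $|S_i|=N$, and $|S_i\cap S_j|\le\log s$ for $i\ne j$ \cite{NW94}. Define $G_i(y)=f(y|_{S_i})$. We claim that $C(G_1,\ldots,G_s)\ne0$ for every nonzero multilinear $C$ with $\pg(C)\le s$.

Suppose otherwise. For some $i$, the polynomial $C(G_1,\ldots,G_{i-1},z_i,\ldots,z_s)$ is nonzero and vanishes when $z_i=G_i$. Fix $z_{i+1},\ldots,z_s$ and the variables outside $S_i$ so that it stays nonzero, and write $x$ for the variables in $S_i$. By multilinearity, what remains is $A(x)+z_iB(x)$, with $A=-fB$ and $B\ne0$.

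After this restriction, each $G_j$ with $j<i$ is multilinear in at most $\log s$ variables, so it has at most $s$ monomials. Setting $z_i=0$ and $z_i=1$, we can approximate $A$ and $B$ together with at most $s^2+2s$ products. Choose a point $a$ with $B(a)\ne0$, and put
\[
g(x)=-\frac{A(a+x)\,B(a+x)^{p-1}}{B(a)^p}=f(a+x)\,\frac{B(a+x)^p}{B(a)^p}.
\]
The first expression gives $\pg(g)\le(s+1)^2$. In $\mathcal A$ we have $B(a+x)^p=B(a)^p$, so the second gives $g_{[d]}=f$. This contradicts (\ref{eq:hard}).

The polynomial $C(G_1,\ldots,G_s)$ has degree at most $sd$, so it is nonzero somewhere on any grid of side $sd+1$. The image of that grid under $(G_1,\ldots,G_s)$ is the hitting set. Its size is at most $(sd+1)^{O(N^2)}=2^{s^{o(1)}}$, and it can be listed in time $2^{s^{o(1)}}$.
\end{proof}

\end{document}
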